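# Unbounded growth of a soliton in a dilute soliton gas for the quartic gKdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $\partial_tu+\partial_x(\partial_x^2u+u^4)=0$, which is $L^2$-subcritical and not integrable. Its finite energy solutions are bounded and its solitons are stable. The physical theory of soliton turbulence, going back to Krylov and Yan'kov, predicts that the largest soliton of a nonintegrable soliton gas keeps growing at the expense of the others.

We prove that this happens in a very dilute gas, with no limit on the size reached. We construct a smooth bounded initial datum, made of one large soliton and an infinite train of solitons whose speeds tend to $1$. The solution is global. At all positive times it is the sum of a uniformly bounded function and of one soliton, whose amplitude tends to infinity. As a consequence, the zero solution and the solitons are unstable under perturbations which are small in $W^{k,\infty}$, for any $k$.

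The main step is a stability result for a train of solitons crossed by a dispersed wave of arbitrarily large mass.

## 1. Introduction

We study real solutions of the quartic generalized Korteweg–de Vries equation
$$\partial_tu+\partial_x(\partial_x^2u+u^4)=0,\qquad t,x\in\mathbb R.\tag{1.1}$$
By Kenig, Ponce and Vega [9], it is globally well-posed in $H^1$. The mass $\int u^2$ and the energy $\int(\frac12u_x^2-\frac15u^5)$ are conserved, and they bound $\|u(t)\|_{H^1}$ for all time. The equation is invariant under the scaling $u\mapsto c^{1/3}u(c^{3/2}t,c^{1/2}x)$. Its solitons are the solutions $Q_c(x-x_0-ct)$, $c>0$, where
$$Q_c(x)=c^{1/3}Q(\sqrt c\,x),\qquad Q(x)=(5/2)^{1/3}\cosh^{-2/3}(3x/2).$$

### 1.1 Known results on solitons and their collisions

*a. The integrable case.* For the KdV equation, with $u^2$ in place of $u^4$, collisions do not change the speeds. These speeds are determined by the eigenvalues of $-\partial_x^2-u/3$. Hence no soliton emerging from decaying data is faster than $\frac43\sup u(0)$, whatever the number of solitons. Wang [21] recently proved global well-posedness of KdV for all data with bounded derivatives of every order.

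*b. Stability for (1.1).* Solitons are orbitally stable in $H^1$ (Weinstein [22]) and asymptotically stable (Martel and Merle [14]). So are sums of distant solitons ordered by increasing speeds (Martel, Merle and Tsai [17]). Tao [20] and Koch and Marzuola [10] proved that small perturbations of one soliton scatter. Martel [13] and Côte [2] constructed solutions with prescribed solitons, and prescribed radiation, at one end of time.

*c. Collisions for (1.1).* Martel and Merle [15] described the collision of a large soliton with a small one. Both survive, the large one gains speed and the small one loses speed. We state this result in Section 5.1. They treated nearly equal speeds in [16]. Liu and Yang [12] recently showed that no collision of two solitons is elastic. All these results concern a single collision.

We use the following notion. Let $S(t)=e^{-t\partial_x^3}$ and $Y=L^2\cap\dot H^{-1/3}$.

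**Definition 1.** An $H^1$ solution $u$ of (1.1) is *resolved*, with speeds $0<\sigma_1<\dots<\sigma_N$ and radiation $\phi\in Y$, if there are functions $X_j(t)$ such that, as $t\to+\infty$,
$$\frac{X_j(t)}t\to\sigma_j,\qquad\Big\|u(t)-\sum_{j=1}^NQ_{\sigma_j}(\cdot-X_j(t))-S(t)\phi\Big\|_Y\to0.$$

### 1.2 Motivation of the problem

Krylov and Yan'kov [11] argued on thermodynamic grounds that, for nonintegrable equations with stable solitons, repeated collisions strengthen the strongest soliton and weaken the others. Zakharov, Pushkarev, Shvets and Yan'kov [23] supported this scenario numerically and called it soliton turbulence; see also [4]. Nonintegrable soliton gases of KdV type have been simulated in [3, 5]. On the rigorous side, Chatterjee [1] proved a statistical form of the scenario for a discrete Schrödinger equation. To our knowledge, the sustained growth of a soliton has not been proved for a partial differential equation.

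In finite mass, the conservation laws stop the growth. The natural question therefore concerns bounded data: *can a soliton running through a bounded gas grow without limit?*

It is not enough to iterate the description of one collision. If the leading soliton grows without limit, the conservation laws force the $H^1$ norm of the radiation to diverge. The known stability results then no longer apply. The wake could concentrate into a faster soliton and catch up with the leader. Moreover, the radiation of each collision has to cross all the solitons hit before.

### 1.3 Main results

We answer the question positively. For a bounded function $f$, set
$$\operatorname{dist}_c(f)=\inf_{X\in\mathbb R}\|f-Q_c(\cdot-X)\|_{L^\infty}.$$

**Theorem 1.1 (Unbounded growth of a soliton).** *There exist $c_*,K>0$ with the following property. For every $c_0\ge c_*$, there are speeds $b_n\in[\frac12,2]$ with $b_n\to1$, and positions $x_n>0$ with $1\le x_{n+1}-x_n\to\infty$, such that (1.1) has a solution $u$ on $[0,\infty)\times\mathbb R$ with*
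$$u(0,x)=Q_{c_0}(x)+\sum_{n\ge1}Q_{b_n}(x-x_n),\tag{1.2}$$
*and the following hold.*

1. *Regularity and uniqueness. The function $u-\sum_{n\ge1}Q_{b_n}(x-x_n-b_nt)$ belongs to $C([0,\infty);H^k)$ for all $k$. The solution is unique in this class, already for $k=1$.*

2. *Growth through the collisions. For each $n$, the solution whose datum is (1.2) truncated after the $n$-th term of the sum is resolved. It has $n$ speeds in $(\frac12,1)$ and one further speed $c_n$, and*
$$K^{-1}c_n^{-11/6}\le c_{n+1}-c_n\le Kc_n^{1/12},\qquad c_n\ge K^{-1}n^{6/17}.$$

3. *Behavior for all time. There are times $0=t_0<t_1<\dots$ tending to infinity such that*
$$\operatorname{dist}_{c_n}(u(t))\le K\qquad\text{for }t_n\le t\le t_{n+1}.$$

*In particular, $\|u(t)\|_{L^\infty}\to\infty$ as $t\to+\infty$.*

**Corollary 1.2 (Instability under bounded perturbations).** *Let $k\ge0$ and $\epsilon>0$.*

1. *There is a smooth solution of (1.1) on $[0,\infty)\times\mathbb R$ with $\|u(0)\|_{W^{k,\infty}}\le\epsilon$ and $\|u(t)\|_{L^\infty}\to\infty$.*

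2. *There is a smooth solution with $\|u(0)-Q\|_{W^{k,\infty}}\le\epsilon$ and $\operatorname{dist}_{c(t)}(u(t))\le\epsilon$ for all $t\ge0$, where $c(t)$ is nondecreasing and tends to infinity.*

**Remark 1.** Each $x_{n+1}$ may be any number which is large enough in terms of the previous choices. The speeds satisfy $|b_{n+1}-1|\le Kc_n^{-1/3}$. They are adjusted so that the solitons left in the wake are ordered and never collide with each other. The proof gives no explicit lower bound on the spacing, hence no growth rate in terms of $t$. We do not treat gases of exactly identical solitons, gases of positive density, or a periodic box.

**Remark 2.** The main ingredient is Proposition 4.1. It shows that a dispersed wave of any mass crosses a train of solitons, stays dispersed, and changes the speeds by $o(1)$. The usual modulation estimates only bound this change by the mass of the wave, which is not enough to preserve the order of the speeds. The gain comes from the fact that a soliton transmits each frequency with a coefficient of modulus one.

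Section 2 collects linear and modulation estimates. Section 3 constructs an approximate solution describing a wave which crosses several solitons. Section 4 proves its stability. Theorem 1.1 and Corollary 1.2 are proved in Section 5. Two technical proofs are postponed to the appendices.

## 2. Preliminary results

### 2.1 Function spaces and the Cauchy problem

For $s=0,1$, let $Y^s$ be the space with norm $\|\max(|\xi|^{-1/3},|\xi|^s)\hat f\|_{L^2}$, so that $Y^0=Y$. Splitting frequencies gives
$$\|\partial_xF\|_Y\le\|F\|_{H^1},\qquad\|f\|_Y\lesssim\|f\|_{L^2}+\|f\|_{L^2}^{1/3}\sup_{|\xi|\le1}|\hat f|^{2/3}.\tag{2.1}$$
If $f=f_1+f_2$, averaging over intervals gives
$$\|f\|_{L^\infty}\le\|f_1\|_{L^\infty}+C\|f_x\|_{L^2}^{1/2}\|f_2\|_{L^2}^{1/2}.\tag{2.2}$$
In particular, a resolved solution minus its solitons tends to zero in $L^\infty$.

On a time interval $I$ starting at $T$, set $\mathcal If(t)=\int_T^tS(t-t')f(t')\,dt'$. Let $\mathcal V^s(I)$ be the space of functions $v$ such that $S(-t)v(t)$ is bounded and has finite quadratic variation in $Y^s$. Let $\mathcal U^s(I)\subset\mathcal V^s(I)$ be the corresponding atomic space $U^2$; see Hadac, Herr and Koch [8]. We omit the index $s=0$. If $v\in\mathcal V^s(I)$, then $S(-t)v(t)$ has limits in $Y^s$ at the ends of $I$.

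**Lemma 2.1 (Quartic estimates).** *The following hold uniformly in $I$.*

(i) *For $s=0,1$, $\ \|\mathcal I\partial_x(v^4)\|_{\mathcal U^s}\lesssim\|v\|_{\mathcal V}^3\|v\|_{\mathcal V^s}$.*

(ii) *If $v_1,\dots,v_4$ stay bounded in $\mathcal V$ and $\|v_1\|_{L^\infty_{t,x}}\to0$, then $\|\mathcal I\partial_x(v_1v_2v_3v_4)\|_{\mathcal U}\to0$.*

This is a variant of estimates in [7, 20, 10]. It is proved in Appendix A.

**Lemma 2.2 (Finite time estimates).** *Let $u$ solve (1.1) and let $v_t+\partial_x(v_{xx}+v^4)=\partial_xF$. Assume that both are bounded by $M$ in $H^1$ for $|t-t_0|\le\theta$. Then, on this interval,*
$$\|u-v\|_Y\le C(M,\theta)\big(\|(u-v)(t_0)\|_Y+\|F\|_{L^1_tH^1}\big).$$
*Moreover, if solutions satisfy $u^\nu(0)\rightharpoonup u(0)$ in $H^1$, then $u^\nu\to u$ locally uniformly and in $L^2_{loc}(\mathbb R;H^1_{loc})$.*

*Proof.* The theory of [9] bounds $u_x$ in $L^1_tL^\infty_x$ and $u_{xx}$ in $L^\infty_xL^2_t$ in terms of $M$ and $\theta$. For $z=v-u$,
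$$\frac12\frac d{dt}\int z^2=-\int u_x\big((u+z)^4-u^4-4u^3z\big)+\int zF_x.$$
Gronwall's lemma gives the $L^2$ bound. Duhamel's formula then controls the frequencies $|\xi|\le1$. The last claim follows from the bound on $u^\nu_{xx}$, compactness, and the uniqueness just proved. $\square$

### 2.2 Linear estimates around several solitons

Let $\mathcal L_\sigma=-\partial_y^2+\sigma-4Q_\sigma^3$ and $\Lambda Q_\sigma=\partial_\sigma Q_\sigma$. Set
$$\lambda_\sigma(h)=\frac{\int h\,\mathcal L_\sigma Q_\sigma''}{\int(Q_\sigma')^2},\qquad B_\sigma h=4Q_\sigma^3h-\lambda_\sigma(h)Q_\sigma.$$
For $0<a\le\sqrt\sigma/10$, let $L^2_a=\{h:e^{ay}h\in L^2\}$, and define $H^1_a$ similarly.

We use the following theorem of Pego and Weinstein [19]. On $L^2_a$, the operator $A=\partial_y\mathcal L_\sigma$ has the isolated eigenvalue $0$, with generalized eigenspace spanned by $Q_\sigma'$ and $\Lambda Q_\sigma$. If $P$ is the associated spectral projection, then
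$$\|e^{tA}(1-P)\|_{L^2_a\to L^2_a}\le Ce^{-t/C},\qquad t\ge0.\tag{2.3}$$
Their theorem assumes that $A$ has no nonzero eigenvalue in $L^2$. This assumption holds for (1.1); see [10, Sections 1 and 2]. Since $\int Q_\sigma\Lambda Q_\sigma\ne0$, we also have
$$\|h\|_{L^2_a}\lesssim\|(1-P)h\|_{L^2_a}+\Big|\int hQ_\sigma\Big|+\Big|\int hQ_\sigma'\Big|.\tag{2.4}$$

Now fix speeds $\sigma_1,\dots,\sigma_N\ge\frac14$, in any order. Fix exponents $a_1\le\dots\le a_N$ with $0<a_j\le\sqrt{\sigma_j}/10$. Consider $C^1$ curves $X_1<\dots<X_N$ on $I$ such that
$$|X_j'/\sigma_j-1|\le\epsilon_1,\qquad(1+\sigma_j/\sigma_i)\,e^{-a_i(X_j-X_i)}\le\epsilon_1\quad(i<j).\tag{2.5}$$
Write $y_j=x-X_j(t)$ and $q_j=Q_{\sigma_j}(y_j)$. Let $B_j,\lambda_j$ be $B_{\sigma_j},\lambda_{\sigma_j}$ acting in the variable $y_j$. Define the functions of time
$$\ell_j(z)=\sigma_j^{1/4}\big\|e^{-a_j|y_j|}(|z_x|+\sqrt{\sigma_j}|z|)\big\|_{L^2_x},\qquad\ell=\sum_j\ell_j,$$
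$$|G|_j=\sigma_j^{-1/4}\|e^{a_j|y_j|}G\|_{L^2_x},\qquad\pi_j(z)=\sigma_j^{2/3}\Big|\int zq_j\Big|+\sigma_j^{1/6}\Big|\int z\,\partial_xq_j\Big|.$$
The powers of $\sigma_j$ make the next estimates scale invariant. They matter only in Section 5.1.

**Lemma 2.3 (Linear estimates).** *For $\epsilon_1$ small, the following hold. The constants and $\epsilon_1$ depend only on $N$ and on the ratios $a_j/\sqrt{\sigma_j}$.*

(i) *$\|\ell(v)\|_{L^2_t}\lesssim\|v\|_{\mathcal U}$, and $\|\ell(\mathcal I(\partial_xG+H))\|_{L^2_t}\lesssim\big\||G|_j+\sigma_j^{-1/2}|H|_j\big\|_{L^2_t}$.*

(ii) *$\|\mathcal I\partial_xG\|_{\mathcal V}\lesssim\||G|_j\|_{L^2_t}$ and $\|\mathcal IH\|_{\mathcal V}\lesssim\|H\|_{L^1_tY}$. For $0<\mu\le1$,*
$$\|\mathcal IH\|_{\mathcal V}\lesssim\mu^{1/6}\|H\|_{L^1_{t,x}}+\mu^{-1/3}\||H|_j\|_{L^2_t}.$$

(iii) *If $z\in C(I;H^1)$ solves*
$$z_t+z_{xxx}+\sum_j\partial_xB_jz=f+\sum_j(\partial_xG_j+H_j),\tag{2.6}$$
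*then*
$$\|\ell(z)\|_{L^2_t}+\|z\|_{\mathcal V}\lesssim\|z(T)\|_Y+\|\mathcal If\|_{\mathcal U}+\sum_j\Big(\big\||G_j|_j+\sigma_j^{-1/2}|H_j|_j+\pi_j(z)\big\|_{L^2_t}+\|\mathcal IH_j\|_{\mathcal V}\Big).$$

The proof is given in Appendix B.

### 2.3 Decomposition of the solution

Suppose that a solution $u(t)$ is close in $L^\infty$ to a sum of distant solitons with speeds $\sigma_j$. As in [17], the implicit function theorem gives $C^1$ parameters $c_j(t)$ and $X_j(t)$ such that
$$u=\sum_jR_j+w,\qquad R_j=Q_{c_j}(y_j),\qquad\int wR_j=\int w\,\partial_xR_j=0.\tag{2.7}$$
We call $X_{j+1}-X_j$ the *gaps*, and we set
$$\delta=\sum_j\Big|\frac{c_j}{\sigma_j}-1\Big|,\qquad\iota=\sum_{j<N}e^{-a_1(X_{j+1}-X_j)},\qquad m_j(w)=\sigma_j^{-1/3}\|e^{-a_j|y_j|}w\|_{L^\infty}.$$
Note that $m_j(w)\lesssim\min(\ell_j(w),\|w\|_{L^\infty})$.

Expand $u^4=w^4+\sum_j(R_j^4+4R_j^3w+\mathcal N_j)$. Here $\mathcal N_j$ consists of $6R_j^2w^2+4R_jw^3$ and of terms divisible by $R_iR_j$ with $i\neq j$. Then
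$$w_t+w_{xxx}+\sum_j\partial_xB_jw=-\partial_x(w^4)+\sum_j(\partial_xG_j^w+H_j),\tag{2.8}$$
where
$$G_j^w=(X_j'-c_j)R_j-\lambda_j(w)q_j+4(q_j^3-R_j^3)w-\mathcal N_j,\qquad H_j=-c_j'\,\Lambda Q_{c_j}(y_j).$$

Write $m_j=m_j(w)$. Differentiating $\int w\,\partial_xR_j=0$ gives
$$X_j'-c_j=\lambda_j(w)+O\big((\delta+m_j)m_j+\iota\big).$$
When we differentiate $\int wR_j=0$, the terms linear in $w$ cancel, because $R_j'''+4R_j^3R_j'=c_jR_j'$. Thus, with constants depending on the speeds,
$$|X_j'-c_j|\lesssim m_j+\iota,\qquad|c_j'|\lesssim m_j^2+\iota,\tag{2.9}$$
$$|G_j^w|_j+\pi_j(w)\lesssim(\delta+m_j)m_j+\iota,\tag{2.10}$$
$$\Big|c_j'-\kappa_j\int q_j^2\,\partial_xq_j\,w^2\Big|\lesssim(\delta+m_j)m_j^2+\iota,\qquad\kappa_j=\frac6{\int Q_{\sigma_j}\Lambda Q_{\sigma_j}}.\tag{2.11}$$

## 3. Construction of a wave crossing a train of solitons

In Sections 3 and 4, the speeds are fixed and $a_j=a=\min_i\sqrt{\sigma_i}/10$ for all $j$.

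### 3.1 Transmission of a plane wave by one soliton

**Lemma 3.1.** *Let $\sigma$ be one of the speeds. For $\xi\neq0$, let $\Omega=\xi^3+\sigma\xi$. There exist functions $g,\Gamma,k$ of $(y,\xi)$ and a function $\tau(\xi)$ with the following properties. They are smooth, and they are conjugated under $\xi\mapsto-\xi$. Primes denote derivatives in $y$.*

(i) *$g=e^{i\xi y}+\Gamma'$, $\ \Gamma'-i\xi\Gamma=k$, $\ \Gamma'''-\sigma\Gamma'+i\Omega\Gamma=-B_\sigma g$, and $\int gQ_\sigma=\int gQ_\sigma'=0$.*

(ii) *$|g|+e^{3a|y|}|k|\le C$, uniformly in $\xi$.*

(iii) *Locally uniformly in $\xi\ne0$, and after any number of derivatives in $\xi$,*
$$k=O(e^{-2a|y|}),\qquad e^{-i\xi y}\Gamma=O(\min(1,e^{-2ay})),\qquad e^{-i\xi y}g-\tau=O(\min(1,e^{2ay})).$$

(iv) *$|\tau|=1$, and $|g|$ is even in $y$.*

*Proof. Step 1. Construction of $g$.* By (2.3), $i\Omega$ is in the resolvent set of $A$. Solve
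$$(i\Omega-A)h=-4(Q_\sigma^3e^{i\xi y})'\quad\text{in }L^2_a.$$
Then $g_0=e^{i\xi y}+h$ satisfies $i\Omega g_0=Ag_0$. Pairing with $Q_\sigma$ gives $\int g_0Q_\sigma=0$. Subtract a multiple of $Q_\sigma'$ from $g_0$ to obtain $g$ with $\int gQ_\sigma'=0$. Then $(i\Omega-A)g$ is a multiple of $Q_\sigma'$, and pairing with $Q'_\sigma$ identifies it:
$$i\Omega g+g'''-\sigma g'+(B_\sigma g)'=0.\tag{3.1}$$
A solution of (3.1) in $L^2_a$ is a multiple of $Q_\sigma'$. It therefore vanishes if it is orthogonal to $Q_\sigma'$.

The operator $(i\Omega-A)^{-1}(1-P)\partial_y$ is bounded on $L^2_a$ uniformly in $\Omega$; see Step 1 of Appendix B. By (2.4), $\|g-e^{i\xi y}\|_{L^2_a}\le C$. Hence $F=-B_\sigma g$ satisfies $\|e^{3a|y|}F\|_{L^1}\le C$, uniformly in $\xi$.

*Step 2. Construction of $k$ and $\Gamma$.* With $\mu=(\sigma+\frac34\xi^2)^{1/2}\ge10a$, we have the factorization
$$\partial_y^3-\sigma\partial_y+i\Omega=\big((\partial_y+\tfrac{i\xi}2)^2-\mu^2\big)(\partial_y-i\xi).$$
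Set
$$k=-\frac1{2\mu}e^{-i\xi y/2-\mu|y|}*F,\qquad\Gamma(y)=-\int_y^\infty e^{i\xi(y-y')}k(y')\,dy',\qquad\tau=1-i\xi\int e^{-i\xi y}k.$$
The functions $\Gamma'$ and $g-e^{i\xi y}$ solve the same constant coefficient equation, and this equation has only one solution in $L^2_a$. This proves (i). Since $|k|\lesssim\mu^{-1}e^{-3a|y|}$ and $g=e^{i\xi y}+i\xi\Gamma+k$, we get (ii). The same formulas give (iii).

*Step 3. Symmetry.* The function $\overline{g(-y)}-\bar\tau g(y)$ solves (3.1), belongs to $L^2_a$, and is orthogonal to $Q_\sigma'$. So it vanishes. Letting $y\to-\infty$ gives $|\tau|=1$, and then $|g(-y)|=|g(y)|$. $\square$

### 3.2 The approximate solution

Let $\phi,\psi$ be real functions with Fourier transforms in $C_c^\infty(\mathbb R\setminus\{0\})$. We consider two free waves. The wave $S(t)\phi$ lies behind all the solitons. The wave $S(t-s)\psi(\cdot-x_*)$ is emitted at the point $(s,x_*)$ and has to cross the first $n$ solitons.

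Precisely, assume (2.5) and
$$T\ge1,\qquad T-s\ge1,\qquad X_1\ge0,\qquad X_j\ge x_*\ \text{ for }j>n.$$
Write $t'=t-s$ and $X_j^*=X_j-x_*$. Let $g_j,\Gamma_j,k_j,\tau_j$ be given by Lemma 3.1 for the speed $\sigma_j$. For $j\le n$ and a function $f(y,\xi)$, set
$$[f]_j=\frac1{\sqrt{2\pi}}\int e^{i(X_j^*\xi+t'\xi^3)}\,\hat\psi(\xi)\,\tau_{j+1}(\xi)\cdots\tau_n(\xi)\,f(y_j,\xi)\,d\xi.$$
For $j>n$, set $[f]_j=0$. We define
$$V=S(t)\phi+S(t')\psi(\cdot-x_*)+\sum_{j\le n}\partial_x[\Gamma_j]_j.$$

It is important to separate two kinds of constants. Those in $\lesssim$ depend only on the speeds and on a bound for $\|\psi\|_{L^2}$. Those denoted by $C_{\phi,\psi}$ may depend on $\phi$ and $\psi$ in any way. We set
$$\varepsilon(t)=C_{\phi,\psi}\big(\iota(t)+t^{-3/2}+t'^{-3/2}\big).$$

**Proposition 3.2 (Approximate solution).** *There is a function $r_0(t)\ge0$ such that, with $r=r_0+\varepsilon$, the following hold.*

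(i) *Size:*
$$\|r_0\|_{L^2_t}\lesssim1,\qquad r_0+\|V\|_{L^\infty_x}\le C_{\phi,\psi}(t^{-1/2}+t'^{-1/2}),\qquad m_j(V)\lesssim r,\qquad\pi_j(V)\lesssim\varepsilon.$$

(ii) *Equation: $V_t+V_{xxx}+\sum_j\partial_xB_jV=\sum_j\partial_xG_j^V$, with $|G_j^V|_j\lesssim|X_j'-\sigma_j|\,r+\varepsilon$.*

(iii) *No transfer of mass at the quadratic order:*
$$\Big|\int_T^t\!\!\int q_j^2\,\partial_xq_j\,V^2\Big|\lesssim\int_T^t\big(|X_j'-\sigma_j|\,r^2+\varepsilon\big)+\frac{C_{\phi,\psi}}{T-s}.$$

(iv) *Initial data: if $X_n^*(T)/(T-s)\to-\infty$, then $\sum_{j\le n}\|\partial_x[\Gamma_j]_j(T)\|_Y\to0$.*

*Proof. Step 1. Form of $V$ near each soliton.* By Lemma 3.1 (iii), the functions $e^{-i\xi y}\Gamma_j'$ have bounded derivatives in $\xi$, uniformly in $y$. So van der Corput's lemma gives the bound on $\|V\|_{L^\infty}$.

Near the soliton $j\le n$, the term $\partial_x[\Gamma_i]_i$ is exponentially small if $i<j$. If $i>j$, it is exponentially close to the free wave obtained by multiplying $\hat\psi$ by $(\tau_i-1)\tau_{i+1}\cdots\tau_n$. These multipliers telescope:
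$$1+\sum_{j<i\le n}(\tau_i-1)\tau_{i+1}\cdots\tau_n=\tau_{j+1}\cdots\tau_n.$$
By nonstationary phase, $m_j(S(t)\phi)\le C_{\phi,\psi}t^{-3/2}$ for all $j$. In the same way, $m_j(S(t')\psi(\cdot-x_*))\le C_{\phi,\psi}t'^{-3/2}$ for $j>n$. Hence, for all $j$,
$$m_j(V-[g_j]_j)\lesssim\varepsilon.\tag{3.2}$$
The orthogonality conditions on $g_j$ then give $\pi_j(V)\lesssim\varepsilon$.

*Step 2. Stationary phase.* For $j\le n$ and $X_j^*<0$, set
$$\xi_j=\Big(\frac{-X_j^*}{3t'}\Big)^{1/2},\qquad\theta_j=X_j^*\xi_j+t'\xi_j^3,\qquad A_j=\frac{e^{i\pi/4}}{(6t'\xi_j)^{1/2}}\,(\hat\psi\,\tau_{j+1}\cdots\tau_n)(\xi_j).$$
Set $A_j=0$ otherwise. For $f=g_j$ or $f=k_j$,
$$[f]_j=2\operatorname{Re}\big(A_je^{i\theta_j}f(y_j,\xi_j)\big)+O\big(C_{\phi,\psi}t'^{-3/2}\big).\tag{3.3}$$
The remainder carries a polynomial weight in $y_j$ when $f=g_j$, and the weight $e^{-2a|y_j|}$ when $f=k_j$.

Let $r_0=\sum_j|A_j|$. By (3.2), (3.3) and Lemma 3.1 (ii), we have $m_j(V)+|[k_j]_j|_j\lesssim r$. Moreover,
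$$-6t'\xi_j\xi_j'=X_j'+3\xi_j^2\ge\sigma_j/2.$$
Changing variables from $t$ to $\xi_j$, and using $|\tau_i|=1$, we obtain $\int|A_j|^2dt\lesssim\|\psi\|_{L^2}^2$. This proves (i).

*Step 3. The equation.* By Lemma 3.1 (i),
$$(\partial_t+\partial_x^3)[\Gamma_j]_j=-B_j[g_j]_j-(X_j'-\sigma_j)[k_j]_j.$$
Thus (ii) holds with $G_j^V=B_j(V-[g_j]_j)-(X_j'-\sigma_j)[k_j]_j$.

*Step 4. The quadratic term.* Since $|g_j|$ is even, $\int Q_{\sigma_j}^2Q_{\sigma_j}'|g_j|^2=0$. So (3.2) and (3.3) give
$$\int q_j^2\,\partial_xq_j\,V^2=2\operatorname{Re}\big(A_j^2\,p(\xi_j)\,e^{2i\theta_j}\big)+O(\varepsilon),\qquad p(\xi)=\int Q_{\sigma_j}^2Q_{\sigma_j}'g_j^2=O(1).$$
With $\Omega_j=\xi_j^3+\sigma_j\xi_j$, we have $\theta_j'=\Omega_j+(X_j'-\sigma_j)\xi_j$. Therefore
$$e^{2i\theta_j}=\frac{(e^{2i\theta_j})'}{2i\Omega_j}-(X_j'-\sigma_j)\frac{\xi_j}{\Omega_j}e^{2i\theta_j}.$$
The second term contributes $O(|X_j'-\sigma_j|r^2)$, because $\xi_j/\Omega_j\le1/\sigma_j$. We integrate the first term by parts in time. The function $A_j^2p(\xi_j)/\Omega_j$ is bounded by $C_{\phi,\psi}/t'$, and its derivative by $C_{\phi,\psi}/t'^2$. This proves (iii).

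*Step 5. Initial data.* By (2.1), it suffices to show that $[\Gamma_j]_j(T)\to0$ in $H^1$. In the region $x-x_*\ge X_j^*/2$, we have $y_j\ge|X_j^*|/2$, and we use the decay of $\Gamma_j$. In the other region, the phase $(x-x_*)\xi+t'\xi^3$ has derivative comparable to $x-x_*$ on the support of $\hat\psi$. One integration by parts gives the bound $C_{\phi,\psi}|x-x_*|^{-1}$ for the function and its derivative. $\square$

## 4. Stability of a train of solitons with large radiation

**Proposition 4.1.** *Let $\sigma_1,\dots,\sigma_N\geq\frac14$ be distinct, let $0\le n\le N$, and let $\phi,\psi\in Y$. Let $u^\nu$ be solutions of (1.1), bounded in $H^1$, such that as $\nu\to\infty$*
$$\Big\|u^\nu(T^\nu)-\sum_jQ_{\sigma_j}(\cdot-X_j^\nu)-S(T^\nu)\phi-S(T^\nu-s^\nu)\psi(\cdot-x^\nu)\Big\|_Y\to0.$$
*Assume that the following quantities tend to $+\infty$:*

- *the gaps $X_{j+1}^\nu-X_j^\nu$;*
- *if $\phi\ne0$, the numbers $T^\nu$ and $X_1^\nu$;*
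- *if $\psi\neq0$, the numbers $T^\nu-s^\nu$, $\ X_j^\nu-x^\nu$ for $j>n$, and $(x^\nu-X_j^\nu)/(T^\nu-s^\nu)$ for $j\le n$.*

*Then, for every $\epsilon>0$, there is $d>0$ such that the following holds for large $\nu$. The decomposition (2.7) of $u^\nu$ exists for $t\ge T^\nu$ as long as all the gaps are at least $d$. On this interval:*

(a) *$\delta+\|w\|_{L^\infty}+\sum_j|X_j'-\sigma_j|\le\epsilon$.*

(b) *If $\psi=0$, then $\|w-S(t)\phi\|_{\mathcal V}+\|\ell(w)\|_{L^2_t}\le\epsilon$.*

(c) *If $\sigma_1<\dots<\sigma_N$, the interval is $[T^\nu,\infty)$. The solution $u^\nu$ is then resolved, and its speeds tend to $\sigma_1,\dots,\sigma_N$ as $\nu\to\infty$.*

*Proof.* If a profile vanishes, we omit the terms attached to it. Fix $\eta\in(0,1)$. Choose $\phi_\eta,\psi_\eta$ as in Section 3.2, within $\eta$ of $\phi,\psi$ in $Y$. The constants in $\lesssim$ do not depend on $\eta$, $d$ or $\nu$. We write $o(1)$ for a quantity which tends to zero as $d,\nu\to\infty$ with $\eta$ fixed. We drop the index $\nu$.

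*Step 1. Bootstrap setting.* By dispersion and (2.2), the decomposition exists at time $T$, and $\delta(T)+|X_j(T)-X_j^\nu|=o(1)$. Let $V$ be the function of Section 3.2 built from $\phi_\eta$, $\psi_\eta$ and the curves $X_j(t)$. Set
$$z=w-V,\qquad L(t)=\|\ell(z)\|_{L^2(T,t)},\qquad Z(t)=\|z\|_{\mathcal V([T,t])}.$$
By Proposition 3.2 (iv), $\|z(T)\|_Y\le2\eta+o(1)$. We work on the largest interval where the gaps are at least $d$ and
$$\delta+L+Z\le\epsilon_0.\tag{4.1}$$
Here $\epsilon_0$ is small and independent of $\eta$. The three quantities in (4.1) are continuous in $t$.

Since $w$ is bounded in $H^1$, (2.2) gives
$$\|w\|_{L^\infty}+\|z\|_{L^\infty}\lesssim Z^{1/2}+o(1).\tag{4.2}$$
So the decomposition persists, and by (2.9) the numbers $|X_j'-\sigma_j|$ are small. In particular (2.5) holds. As the speeds are distinct, each gap varies monotonically at a rate bounded from below. Hence
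$$\|\varepsilon\|_{L^1_t}+\|r\|_{L^\infty_t}+\|V\|_{L^\infty_{t,x}}=o(1),\qquad\|r\|_{L^2_t}\lesssim1.\tag{4.3}$$
By Proposition 3.2 (ii) and Lemma 2.3 (ii), we also have $\|V\|_{\mathcal V}\lesssim1$.

*Step 2. Estimate of $z$.* The function $z$ solves (2.6) with $f=-\partial_x(w^4)$ and $G_j=G_j^w-G_j^V$. Lemma 2.1 and (4.3) give
$$\|\mathcal If\|_{\mathcal U}\lesssim Z^4+o(1).$$
Next, $m_j(w)\lesssim r+m_j(z)$. So (2.9), (2.10) and Proposition 3.2 give
$$|X_j'-\sigma_j|\lesssim\delta+r+\ell(z),\tag{4.4}$$
$$|G_j|_j+\pi_j(z)\lesssim\delta r+r^2+\varepsilon+\big(\delta+r+\|z\|_{L^\infty}\big)\ell(z).$$

By (2.9), we can split $c_j'$ into a part $O(r^2+\varepsilon)$ and a part $O(m_j(z)^2)$. The first part is bounded in $L^1_t$ and is $o(1)$ in $L^2_t$. The second is $O(L^2)$ in $L^1_t$ and $O(\|z\|_{L^\infty}L)$ in $L^2_t$. Apply the last bound of Lemma 2.3 (ii) to the first part, with $\mu\to0$ slowly, and the $L^1_tY$ bound to the second. We obtain
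$$\||H_j|_j\|_{L^2_t}+\|\mathcal IH_j\|_{\mathcal V}\lesssim o(1)+\epsilon_0^{1/2}L.$$
We now use Lemma 2.3 (iii), and absorb the terms $\epsilon_0^{1/2}L$ and $Z^4$:
$$L(t)+Z(t)\lesssim\eta+o(1)+\Big(\int_T^t\delta^2r^2\Big)^{1/2}.\tag{4.5}$$

*Step 3. Variation of the speeds.* By (2.11),
$$\Big|c_j'-\kappa_j\int q_j^2\,\partial_xq_j\,V^2\Big|\lesssim(\delta+r)r^2+r\,\ell(z)+\ell(z)^2+\varepsilon.$$
We integrate in time and use Proposition 3.2 (iii), (4.3) and (4.4). This gives
$$\delta(t)\lesssim o(1)+L(t)+\int_T^t\delta r^2.$$
Together with (4.5) and the Cauchy–Schwarz inequality,
$$(\delta+L+Z)^2(t)\lesssim\eta^2+o(1)+\int_T^t\delta^2r^2.$$
Since $\int r^2\lesssim1$, Gronwall's lemma yields
$$\delta+L+Z\le C\eta+o(1),$$
with $C$ independent of $\eta$. For $\eta$ small, and then $d,\nu$ large, this improves (4.1).

*Step 4. Conclusion.* Taking $\eta$ small gives (a), by (4.2) and (2.9). If $\psi=0$, then $V=S(t)\phi_\eta$ and $\|\ell(V)\|_{L^2_t}=o(1)$, which gives (b).

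If the speeds are increasing, so are the gaps, and the interval is unbounded. By (2.9), $c_j'\in L^1_t$ and $X_j'-c_j\in L^2_t$. So $c_j(t)$ and $X_j(t)/t$ have the same limit. Since $w=V+z\in\mathcal V$, the function $S(-t)w(t)$ converges in $Y$. This proves (c). $\square$

**Corollary 4.2.** *Let $c>b\geq\frac14$ and let $U$ be an $H^1$ solution. Assume that, as $t\to-\infty$,*
$$\|U(t)-Q_c(\cdot-\rho_1(t))-Q_b(\cdot-\rho_2(t))\|_Y\to0,\qquad\rho_2-\rho_1\to+\infty.$$
*Then the same convergence holds in $H^1$, for suitable functions $\rho_1,\rho_2$.*

*Proof.* Apply Proposition 4.1 with $\phi=\psi=0$ and $T^\nu\to-\infty$. For $\epsilon$ small, we find $t_1$ such that $\|w\|_{\mathcal V}+\|\ell(w)\|_{L^2_t}\le\epsilon$ on $(-\infty,t_1]$.

Differentiate (2.8) in $x$. We have $|\partial_x(G_j^w-B_jw)|_j\lesssim\ell_j(w)+\iota$ and $\|H_j\|_{L^1_tY^1}\lesssim1$. So Lemmas 2.1 and 2.3 (ii) give, on any interval $[T,t_1]$,
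$$\|w\|_{\mathcal V^1}\lesssim1+\epsilon^3\|w\|_{\mathcal V^1}.$$
The left side is finite, since $\partial_x^2(w^4)\in L^2([T,t_1]\times\mathbb R)$ by the estimates of [9]. It is therefore bounded independently of $T$. Hence $S(-t)w(t)$ converges in $Y^1$ as $t\to-\infty$. Its limit in $Y$ is zero, so $w(t)\to0$ in $H^1$. Finally, $\delta(t)\to0$. $\square$

## 5. Proofs of the main results

### 5.1 One collision

We state the results of Martel and Merle that we need, rescaled so that the small soliton has speed $1$.

**Theorem 5.1 ([15]).** *There exist $c^*,K>0$ such that for $c\ge c^*$ there is an $H^1$ solution $U_c$ of (1.1) with the following properties. Let $t_c=2c^{-99/100}$.*

(i) *For $t\le-t_c$,*
$$\|U_c(t)-Q_c(\cdot-ct)-Q(\cdot-t)\|_{H^1}\le e^{ct/10}.$$
*If an $H^1$ solution $U$ satisfies $\|U(t)-Q_c(\cdot-\rho_1(t))-Q(\cdot-\rho_2(t))\|_{H^1}\to0$ as $t\to-\infty$ for some $\rho_1,\rho_2$, then it is a space-time translate of $U_c$.*

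(ii) *For $t\ge t_c$, there are $\rho_1,\rho_2$ with $\rho_2-\rho_1\ge ct/4$ and*
$$\|U_c(t)-Q(\cdot-\rho_1)-Q_c(\cdot-\rho_2)\|_{H^1}\le Kc^{-1/3}.$$

(iii) *As $t\to+\infty$, $U_c(t)$ approaches in $H^1(x>t/10)$ a sum of two solitons. Their speeds $\beta(c)$ and $\gamma(c)$ satisfy*
$$0<1-\beta(c)\le Kc^{-1/3},\qquad K^{-1}c^{-17/6}\le\gamma(c)/c-1\le Kc^{-11/12}.$$

(iv) *$\operatorname{dist}_c(U_c(t))\le K$ for all $t$.*

In the numbering of the arXiv version of [15], (i) is Proposition 5.1 and (iii) is Theorem 1.1. The estimates (ii) and (iv) come from Step 1 of the proof of that theorem. For (iv) in the collision region, take the large soliton of speed $1$. The solution is then $O(c^{-99/100})$-close in $H^1$ to an approximate solution. That approximate solution equals $Q(x-\alpha)+O(c^{-1/3})$ in $L^\infty$, with $|\partial_x\alpha|\lesssim c^{-1/3}$.

**Lemma 5.2.** *For $c$ large, $U_c$ is resolved with speeds $\beta(c)$ and $\gamma(c)$. The function $\beta$ is continuous.*

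*Proof. Step 1. Low frequencies.* Let $\zeta=U_c-Q_c(\cdot-ct)-Q(\cdot-t)$. By (i) and Duhamel's formula from $-\infty$,
$$|\hat\zeta(t,\xi)|\lesssim c^Ce^{ct/10}|\xi|\qquad\text{for }t\le-t_c.$$
The conservation laws give $\int U_c^4\lesssim c^{5/6}$, and $c^{5/6}t_c\lesssim1$. Since $\|Q_c\|_{L^1}\lesssim1$, Duhamel's formula on $[-t_c,t_c]$ yields
$$|\hat U_c(t,\xi)|\lesssim1\qquad\text{for }|t|\le t_c,\ |\xi|\le1.\tag{5.1}$$

*Step 2. Scattering.* Take $\sigma_1=1$, $\sigma_2=c$ and $a_j=\sqrt{\sigma_j}/10$. By (ii), the decomposition (2.7) exists on $[t_c,\infty)$, with
$$\delta+\|w\|_{L^2}+\|w\|_{L^\infty}\lesssim c^{-1/3},\qquad X_2-X_1\ge ct/5.$$
By (2.1) and (5.1), $\|w(t_c)\|_Y\lesssim c^{-1/9}$.

For each $j$, the estimates (2.9) and (2.10) are rescalings of those for speed $1$, except that the terms $\iota$ acquire a power of $c$. So (2.5) holds. With constants independent of $c$,
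$$|G_j^w|_j+\sigma_j^{-1/2}|H_j|_j+\pi_j(w)\lesssim c^{-1/3}\ell_j(w)+c^Ce^{-ct/50},$$
$$\|H_j\|_Y\lesssim\ell_j(w)^2+c^Ce^{-ct/50}.$$
Let $M(t)=\|\ell(w)\|_{L^2(t_c,t)}+\|w\|_{\mathcal V([t_c,t])}$. Since $ct_c=2c^{1/100}$, Lemmas 2.1 and 2.3 give
$$M\lesssim c^{-1/9}+c^{-1/3}M+M^2+M^4.$$
By continuity, $M\lesssim c^{-1/9}$ for all $t$. As in Step 4 of the proof of Proposition 4.1, $U_c$ is resolved. Its speeds are those given by (iii).

*Step 3. Continuity.* Let $c^\nu\to c$. By Lemma 2.2 and (i), every weak limit of $U_{c^\nu}(0)$ equals $U_c(0)$. The masses $\int Q_{c^\nu}^2+\int Q^2$ converge, so the convergence is strong in $L^2$. It is strong in $Y$ by (2.1) and (5.1). By Lemma 2.2, $U_{c^\nu}(T^\nu)-U_c(T^\nu)\to0$ in $Y$ for some $T^\nu\to\infty$. Proposition 4.1 (c), with $\psi=0$, gives $\beta(c^\nu)\to\beta(c)$. $\square$

For $b\in[\frac12,2]$, let $U_{c,b}$ be the rescaling of $U_{c/b}$ whose incoming speeds are $c$ and $b$. Its outgoing speeds are $\beta(c,b)=b\beta(c/b)$ and $\gamma(c,b)=b\gamma(c/b)$. For $c\ge c_*$, with $c_*$ large,
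$$0<b-\beta(c,b)\le Kc^{-1/3},\qquad K^{-1}c^{-11/6}\le\gamma(c,b)-c\le Kc^{1/12}.\tag{5.2}$$

### 5.2 Adding a collision to a resolved solution

**Proposition 5.3.** *Let $u$ be a resolved solution with Schwartz initial datum. Assume that its speeds are $\frac12<\beta_1<\dots<\beta_n<1$ and $c\ge c_*$, where $n\ge0$. Let $b\in[\frac12,2]$ satisfy $\beta(c,b)>\beta_n$, with the convention $\beta_0=\frac12$. Let $u_D$ be the solution with datum $u(0)+Q_b(\cdot-D)$. Then, as $D\to+\infty$:*

(i) *$u_D-u-Q_b(\cdot-D-bt)\to0$ in $C([0,T];H^k)$, for all $T$ and $k$.*

(ii) *For $D$ large, $u_D$ is resolved, and its speeds tend to $\beta_1,\dots,\beta_n,\beta(c,b),\gamma(c,b)$.*

(iii) *For $D$ large, $\operatorname{dist}_c(u_D(t))\le K_1$ for all $t\ge t_*$. Here $K_1$ is an absolute constant, $t_*$ depends only on $u$, and $t_*=0$ if $u$ is a single soliton.*

*Proof.* It suffices to argue along a subsequence of an arbitrary sequence $D\to\infty$. The solutions $u_D$ are bounded in $H^1$, uniformly in $t$ and $D$. Let $\phi$ be the radiation of $u$.

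*Step 1. Before the collision.* On $[0,T]$, the function $u+Q_b(\cdot-D-bt)$ solves (1.1) up to a term $\partial_xF$, where $F\to0$ in $L^1_tH^1$. Lemma 2.2 gives the convergence (i) in $Y$. It holds in $H^k$ by persistence of regularity and interpolation.

The convergence in $Y$ therefore holds on $[0,T_D]$ for some $T_D\to\infty$ with $T_D=o(D)$. At time $T_D$ we apply Proposition 4.1, with $\psi=0$ and
$$(\sigma_1,\dots,\sigma_{n+2})=(\beta_1,\dots,\beta_n,c,b).$$
Only the last gap decreases. Fix one small $\epsilon$ and the corresponding $d$. Let $s_D$ be the time at which the last gap reaches $d$, and let $y_D=X_{n+1}(s_D)$. Then $s_D\gtrsim D$, and $y_D-X_j(s_D)\gtrsim D$ for $j\le n$.

At time $s_D-\theta$, the last gap is at least $(c-b)\theta/2$. Applying Proposition 4.1 with smaller values of $\epsilon$, we obtain
$$\lim_{\theta\to\infty}\limsup_{D\to\infty}\Big\|u_D(s_D-\theta)-\sum_{j=1}^{n+2}Q_{\sigma_j}\big(\cdot-X_j(s_D-\theta)\big)-S(s_D-\theta)\phi\Big\|_Y=0.\tag{5.3}$$

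*Step 2. Identification of the collision.* By Lemma 2.2, along a subsequence, $u_D(s_D+t,\cdot+y_D)$ converges to a solution $U(t)$, weakly in $H^1$ for each $t$. We may also assume that the Lipschitz functions $X_j(s_D+t)-y_D$, for $j=n+1,n+2$, converge for $t\le0$.

In this frame, the first $n$ solitons and the wave $S(t)\phi$ tend weakly to zero. By (5.3) and weak lower semicontinuity, $U$ satisfies the hypothesis of Corollary 4.2. By Theorem 5.1 (i), $U$ is a translate of $U_{c,b}$. After adding constants to $s_D$ and $y_D$, we have $U=U_{c,b}$.

*Step 3. The wake during the collision.* Set $v_D(t)=u_D(t)-U(t-s_D,\cdot-y_D)$. Fix $\theta$. On $|t-s_D|\le\theta$, Lemma 2.2 shows that $v_D(t,\cdot+y_D)$ tends to zero locally uniformly and in $L^2_tH^1_{loc}$. Also $U([-\theta,\theta])$ is compact in $H^1$. Hence $v_D$ solves (1.1) on this interval up to a term $\partial_xF$, where $F\to0$ in $L^1_tH^1$.

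Let $\tilde v_D$ be the exact solution with $\tilde v_D(s_D)=v_D(s_D)$. By Lemma 2.2, (5.3) and a diagonal argument, there is $\theta_D\to\infty$, with $\theta_D=o(D)$, such that
$$\sup_{|t-s_D|\le\theta_D}\|\tilde v_D(t)-v_D(t)\|_Y\to0,$$
$$\Big\|\tilde v_D(s_D-\theta_D)-\sum_{j\le n}Q_{\beta_j}\big(\cdot-X_j(s_D-\theta_D)\big)-S(s_D-\theta_D)\phi\Big\|_Y\to0.$$
Apply Proposition 4.1 to $\tilde v_D$, with $\psi=0$. By Lemma 5.2, $U$ is resolved; let $\psi$ now denote its radiation. At the time $T_D'=s_D+\theta_D$, we obtain in $Y$
$$u_D(T_D')=\sum_{j\le n}Q_{\beta_j}(\cdot-\tilde X_j)+Q_{\beta(c,b)}(\cdot-\tilde X_{n+1})+Q_{\gamma(c,b)}(\cdot-\tilde X_{n+2})+S(T_D')\phi+S(\theta_D)\psi(\cdot-y_D)+o(1).$$
Here $y_D-\tilde X_j\gtrsim D$ for $j\le n$, while
$$\tilde X_{n+1}-y_D\sim\beta(c,b)\,\theta_D,\qquad\tilde X_{n+2}-y_D\sim\gamma(c,b)\,\theta_D.$$

*Step 4. After the collision.* Since $\theta_D=o(D)$, Proposition 4.1 applies at time $T_D'$, with $s^\nu=s_D$ and $x^\nu=y_D$. The speeds are now increasing, and part (c) gives (ii).

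It remains to prove (iii). Choose $t_*$ so that, for $t\ge t_*$, the solitons of $u$ are at distance at least $1$ from each other and the remainder is at most $1$ in $L^\infty$. A sum of such separated solitons, with speeds in $[\frac12,2]$, is bounded by an absolute constant. We treat four intervals.

- On $[t_*,T_D]$, use the convergence of Step 1 and (2.2).
- On $[T_D,s_D-\theta_D]$, use Proposition 4.1 (a).
- On $[s_D-\theta_D,T_D']$, use Theorem 5.1 (iv) for $U$, Proposition 4.1 (a) for $\tilde v_D$, and (2.2).
- On $[T_D',\infty)$, use Proposition 4.1 (a) and $\|Q_{\gamma(c,b)}-Q_c\|_{L^\infty}\lesssim1$, which follows from (5.2). $\square$

### 5.3 Unbounded growth. Proof of Theorem 1.1

*Step 1. Induction.* Let $u_0=Q_{c_0}(x-c_0t)$ and $t_0=x_0=0$. Suppose that $u_n$ is resolved, with speeds
$$\tfrac12<\beta_1^n<\dots<\beta_n^n<1\quad\text{and}\quad c_n\ge c_0.$$
If $n\ge1$, choose $t_n\ge t_{n-1}+1$ larger than the time $t_*$ attached to $u_n$.

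Choose $\beta_*<1$ larger than $\beta_n^n$ (if $n\ge1$) and than $1-c_n^{-1/3}$. By (5.2),
$$\beta(c_n,\beta_*)<\beta_*<\beta(c_n,2).$$
By Lemma 5.2, there is $b_{n+1}\in(\beta_*,2)$ such that $\beta(c_n,b_{n+1})=\beta_*$. By (5.2) again, $|b_{n+1}-1|\lesssim c_n^{-1/3}$.

Let $u_{n+1}$ be the solution with datum $u_n(0)+Q_{b_{n+1}}(\cdot-x_{n+1})$. By Proposition 5.3, for any large enough $x_{n+1}\ge x_n+2t_n+n+1$, the following hold.

- The solution $u_{n+1}$ is resolved, with $n+1$ speeds in $(\frac12,1)$ and one speed $c_{n+1}$. After enlarging $K$,
$$K^{-1}c_n^{-11/6}\le c_{n+1}-c_n\le Kc_n^{1/12}.$$
- For $t\ge t_n$, $\ \operatorname{dist}_{c_n}(u_{n+1}(t))\le K_1$.
- The function $\zeta_n=u_{n+1}-u_n-Q_{b_{n+1}}(\cdot-x_{n+1}-b_{n+1}t)$ satisfies $\|\zeta_n(t)\|_{H^{n+1}}\le2^{-n}$ on $[0,t_n]$.

This completes the induction. We have $c_{n+1}^{17/6}-c_n^{17/6}\ge1/K$. This proves part 2, and shows that $c_n\to\infty$ and $b_n\to1$.

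*Step 2. Passage to the limit.* Set
$$u=u_0+\sum_{n\ge1}Q_{b_n}(x-x_n-b_nt)+\sum_{n\ge0}\zeta_n.$$
The last series converges in $C([0,T];H^k)$ for all $T$ and $k$. So $u_n\to u$ locally uniformly with all its spatial derivatives. Hence $u$ solves (1.1) with datum (1.2), and has the stated regularity. Since $u$ and $u_x$ are bounded on each strip $[0,T]\times\mathbb R$, the $L^2$ identity in the proof of Lemma 2.2 gives uniqueness. This proves part 1.

For $t\in[t_n,t_{n+1}]$,
$$u=u_{n+1}+\sum_{k\ge n+2}Q_{b_k}(x-x_k-b_kt)+\sum_{k\ge n+1}\zeta_k.$$
By the choice of the $x_k$, the solitons in the first sum are at distance at least $1$ from each other. Both sums are therefore bounded in $L^\infty$ by an absolute constant. This proves part 3. Finally, $\|u(t)\|_{L^\infty}\ge c_n^{1/3}Q(0)-K$ on $[t_n,t_{n+1}]$, which tends to infinity. $\square$

*Proof of Corollary 1.2.* Let $u$ be given by Theorem 1.1. For part 1, take $\lambda^{1/3}u(\lambda^{3/2}t,\lambda^{1/2}x)$ with $\lambda$ small. For part 2, take $c_0$ large and $\lambda=1/c_0$. The series in (1.2) is bounded in $W^{k,\infty}$ independently of $c_0$. So the initial perturbation and the remainder are both $O(c_0^{-1/3})$. $\square$

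## Appendix A. Proof of Lemma 2.1

The argument combines the bilinear estimate of Grünrock [7] with the separation into resonant and nonresonant interactions used by Tao [20]. We use the following facts from [8, Section 2] on the spaces $U^p$ and $V^p$ adapted to $S(t)$.

- The $U^2$ norm of $\mathcal If$ is computed by testing $f$ against functions of $V^2$.
- Linear and bilinear $L^p_{t,x}$ estimates for free waves extend to $U^p$. They therefore extend to $V^2$ when $p>2$.
- The projections on modulations $\gtrsim1$ and $\ll1$ are bounded on $V^2$. The first one maps $V^2$ into $L^2_{t,x}$.

Let $v_1,\dots,v_5$ have norm $1$ in $V^2$ and dyadic frequencies $\lambda_1\le\dots\le\lambda_5$. We claim that
$$\Big|\iint v_1v_2v_3v_4v_5\Big|\lesssim\lambda_1^{-1/4}\lambda_5^{-5/4}.\tag{A.1}$$
By scaling, assume $\lambda_5=1$. We may assume $\lambda_4\sim1$, since otherwise the integral vanishes.

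The Strichartz and Bernstein inequalities give $\|v_j\|_{L^6}\lesssim\lambda_j^{-1/6}$ and $\|v_j\|_{L^8}+\|v_j\|_{L^\infty}\lesssim1$. By [7], the part of a product of two unit free waves where $|\xi^2-\xi'^2|\ge\kappa$ has $L^2$ norm $O(\kappa^{-1/2})$. Call a pair *transverse* if the moduli of its frequencies are separated by a constant. Its product is then $O(1)$ in $L^p$ for every $p>2$.

*Case 1: $\lambda_2\ll1$.* The pairs $(v_1,v_4)$ and $(v_2,v_5)$ are transverse. Put both products in $L^{12/5}$, and $v_3$ in $L^6$. This gives the bound $\lambda_3^{-1/6}\le\lambda_1^{-1/4}$.

*Case 2: $\lambda_1\ll\lambda_2\sim1$.* Split $v_2,\dots,v_5$ according to the sign of the frequency. Both signs must occur. Let $\Pi$ be the product of two factors of opposite signs, and $\Pi'$ the product of the other two. Let $P_>$ be a smooth projection on $|\xi|\ge\kappa\lambda_1$, with $\kappa$ small, and let $P_\le=1-P_>$. Then
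$$\iint v_1\Pi\Pi'=\iint v_1(P_>\Pi)\Pi'+\iint v_1(P_\le\Pi)(P_>\Pi').$$
The last term vanishes unless the factors of $\Pi'$ also have opposite signs.

For free waves, $\|P_>\Pi\|_{L^2}\lesssim\lambda_1^{-1/2}$ and $\|P_>\Pi\|_{L^3}\lesssim1$. Hence $\|P_>\Pi\|_{L^{12/5}}\lesssim\lambda_1^{-1/4}$, and this extends to $V^2$. The function $v_1$ is transverse to each of the other four. So we conclude with $L^{12/5}\times L^{12/5}\times L^6$. In the last term, we first write $P_\le\Pi$ as an average of translates of $\Pi$.

*Case 3: $\lambda_1\sim1$.* Suppose that $\sum\xi_j=0$ and that all $\xi_j\neq0$. If there are no two disjoint pairs with distinct moduli, then four of the $|\xi_j|$ have a common value $\mu$. Their sum is $2l\mu$ with $l\in\{\pm1,\pm2\}$. Thus $\sum\xi_j^3=(2l-8l^3)\mu^3\ne0$.

By compactness, after splitting the frequencies into finitely many small intervals, one of two situations occurs. Either there are two disjoint transverse pairs, and we argue as in Case 1. Or $|\sum\xi_j^3|\gtrsim1$. Then one factor has modulation $\gtrsim1$; we put it in $L^2$ and the other four in $L^8$. This proves (A.1).

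*Summation.* Let $\omega(\lambda)=\max(1,\lambda^{-1/3})$. The function $\omega$ is nonincreasing and $\lambda\omega(\lambda)^2$ is increasing. Whichever of the five frequencies is the output frequency, its contribution to the $\mathcal U$ norm of $\mathcal I\partial_x(v_1v_2v_3v_4)$ is therefore at most
$$C\,\frac{\lambda_1^{-1/4}}{\omega(\lambda_1)}\cdot\frac{\lambda_5^{-1/4}}{\omega(\lambda_5)^2}=C\min\big(\lambda_1^{1/12},\lambda_1^{-1/4}\big)\min\big(\lambda_5^{5/12},\lambda_5^{-1/4}\big)$$
times the product of the four $\mathcal V$ norms. This is summable over the five frequencies, which proves (i) for $s=0$. For $s=1$, put the extra derivative on the input of highest frequency.

For (ii), by dominated convergence, it suffices to treat fixed frequencies. The factors in the Hölder estimates above are then also bounded in $L^{9/4},L^{9/4},L^6$, or in $L^2,L^6,L^6,L^6,L^6$. So each integrand is bounded in $L^p$ for some $p<1$. It tends to zero in $L^\infty$, because the cutoffs used are convolutions with integrable kernels. Hence it tends to zero in $L^1$. $\square$

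## Appendix B. Proof of Lemma 2.3

*Proof of (i) and (ii).* This is Kato's smoothing effect along moving curves, as in [20, 10]. Let $\varphi_i=1+\tanh(a_iy_i)$ and $\Phi=1+\sum_i\varphi_i$. If $v_t+v_{xxx}=\partial_xG+H$, then
$$\frac d{dt}\int v^2\Phi=-\sum_i\int\Big(3v_x^2\varphi_i'+v^2\big(X_i'\varphi_i'-\varphi_i'''\big)\Big)+2\int(\partial_xG+H)v\Phi.$$
Since $|\varphi_i'''|\le4a_i^2\varphi_i'$, the first term is at most $-\ell(v)^2/C$. After an integration by parts, the second is at most
$$C\big(|G|_j+\sigma_j^{-1/2}|H|_j\big)\ell(v).$$
Here the term $\int Gv\varphi_i'$ is estimated by $\ell_j(v)$ if $\sigma_i\le\sigma_j$, and by $\ell_i(v)$ otherwise. This gives (i) for Duhamel terms and for free waves, hence also for atoms.

Apply the bound for free waves to the high frequencies of a test function, and to the derivative of its low frequencies. By duality, on any interval $J$,
$$\Big\|\int_JS(-t)\,\partial_xG\,dt\Big\|_Y\lesssim\||G|_j\|_{L^2(J)}.$$
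Summing the squares over a partition gives the first bound in (ii). The second is immediate. For the third, use $|\hat H|\lesssim\|H\|_{L^1_x}$ when $|\xi|\le\mu$, and the same duality when $|\xi|\ge\mu$.

*Proof of (iii). Step 1. One soliton.* By scaling, let $\sigma=1$. If $h^0_t+h^0_{yyy}-h^0_y=\partial_yG+H$ and $h^0(T)=0$, then
$$\frac12\frac d{dt}\int(h^0)^2e^{2ay}=-\int\big(3a(h^0_y)^2+(a-4a^3)(h^0)^2\big)e^{2ay}+\int(\partial_yG+H)h^0e^{2ay}.$$
Therefore
$$\|h^0\|_{L^2_tH^1_a}\lesssim\|G\|_{L^2_tL^2_a}+\|H\|_{L^2_tL^2_a}.\tag{B.1}$$

Now let $h_t+h_{yyy}-h_y+\partial_yB_1h=\partial_yG+H$, with $h(T)=0$. Then
$$(\partial_t-A)(h-h^0)=\lambda_1(h)Q'-4\partial_y(Q^3h^0).$$
The projection $1-P$ removes the first term on the right. So (2.3) and (2.4) bound $h$ in $L^2_tL^2_a$. Using (B.1) again, with $G-B_1h$ in place of $G$, we get
$$\|h\|_{L^2_tH^1_a}\lesssim\|G\|_{L^2_tL^2_a}+\|H\|_{L^2_tL^2_a}+\Big\|\,\big|\textstyle\int hQ\big|+\big|\int hQ'\big|\,\Big\|_{L^2_t}.\tag{B.2}$$
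The same argument, with $i\Omega$ in place of $\partial_t$, shows that $(i\Omega-A)^{-1}(1-P)\partial_y$ is bounded on $L^2_a$ uniformly in $\Omega\in\mathbb R$.

*Step 2. Several solitons.* We split $z$ into a free part and exponentially weighted parts, in the spirit of Mizumachi's work on lattice solitons [18]. Write $z=z^0+\sum_jz^j$, where
$$z^0=S(t-T)z(T)+\mathcal If,\qquad z^j=\mathcal I\big(\partial_x(G_j-B_jz)+H_j\big).$$
Let $E$ denote the right side of the estimate in (iii), and assume that $I$ is compact. Set
$$L_j=\|\ell_j(z)\|_{L^2_t},\qquad n_j=\sigma_j^{1/4}\big\|e^{a_jy_j}\big(|z^j_x|+\sqrt{\sigma_j}|z^j|\big)\big\|_{L^2_{t,x}}.$$
The numbers $n_j$ are finite, by the argument giving (B.1).

In the variable $y_j$, the function $z^j$ solves the equation of Step 1 with
$$G=G_j-B_j(z-z^j)+(X_j'-\sigma_j)z^j.$$
The last term is absorbed for $\epsilon_1$ small. So (B.2) gives
$$L_j+n_j\lesssim E+\|\ell_j(z-z^j)\|_{L^2_t}.$$
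We estimate the last norm term by term.

- By (i), $\|\ell_j(z^0)\|_{L^2_t}\lesssim E$.
- For $i>j$, by (i), $\|\ell_j(z^i)\|_{L^2_t}\lesssim E+L_i$.
- For $i<j$, we have $e^{-a_j|y_j|}\le e^{a_iy_i}e^{-a_i(X_j-X_i)}$. So (2.5) gives $\|\ell_j(z^i)\|_{L^2_t}\le\epsilon_1n_i$.

Hence
$$L_j+n_j\lesssim E+\sum_{i>j}L_i+\epsilon_1\sum_{i<j}n_i.$$
A descending induction on $j$ gives $\sum_j(L_j+n_j)\lesssim E+\epsilon_1\sum_jn_j$. Thus $\sum_jL_j\lesssim E$ for $\epsilon_1$ small. The bound on $\|z\|_{\mathcal V}$ now follows from (ii), since $|B_jz|_j\lesssim\ell_j(z)$. $\square$
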